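# Gaussian estimates and harmonic weights for coercive local forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove upper and lower Gaussian estimates for every real second order operator whose bilinear form is bounded and coercive. The operator may be non-symmetric, may depend on time, and may have distributional coefficients. The underlying space may be any Dirichlet space with doubling and the Poincaré inequality. In this generality Aronson's estimates are false. We show that they become true once the heat kernel is divided by its two marginals.

For time-independent forms comparable to the Dirichlet integral, we deduce that the operator and its adjoint have essentially unique positive invariant functions, and that the corresponding Doob transform satisfies two-sided Gaussian bounds. We give applications to form-bounded potentials and drifts, to Dirichlet problems with critical lower order terms, and to Hardy spaces.

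## 1. Introduction and statement of main results

### 1.1. Background

By Aronson's theorem [1], the fundamental solution of a uniformly parabolic equation $\partial_tu=\operatorname{div}(A\nabla u)$ on $\mathbb R^n$ lies between two Gaussians. For short times this persists under subcritical lower order terms, see e.g. [26]. At the critical size it breaks down. For $L=-\Delta+\gamma|x|^{-2}$, $n\ge3$, positive solutions vanish or blow up at the origin, however small $\gamma\ne0$ is.

What survives in this example is an estimate for the Doob transform. There is a positive $L$-harmonic function $h$ such that $\nu=h^2\mu$ is doubling, where $\mu$ is the reference measure, and the kernel of $T_t=e^{-tL}$ satisfies
$$
\frac{C^{-1}}{\nu(B(x,\sqrt t))}e^{-\frac{d(x,y)^2}{c_1t}}\le \frac{T_t(x,y)}{h(x)h(y)}\le \frac{C}{\nu(B(x,\sqrt t))}e^{-\frac{d(x,y)^2}{c_2t}} .
$$
Preisner, Sikora and Yan [22] take the existence of such a *harmonic weight* as their hypothesis, labelled (H1)–(H3). From it, and from a Muckenhoupt condition on $1/h$, they derive an atomic description of the Hardy space $H^1_L$. See also [21].

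The hypothesis has been verified by arguments fitted to particular operators. These include Dirichlet problems in inner uniform domains [10, 14], inverse square potentials [8, 11, 15, 18], and potentials $V\ge0$ with $\Delta^{-1}V\in L^\infty$ [5]. The authors of [22] expect it to hold for many more operators. This raises the question of where harmonic weights come from.

We show that the assumptions of the Lax–Milgram lemma are enough. On $\mathbb R^n$ these read
$$
|\langle Lu,v\rangle|\le\Lambda\|\nabla u\|_2\|\nabla v\|_2,\qquad \langle Lu,u\rangle\ge\lambda\|\nabla u\|_2^2 .
$$
Maz'ya and Verbitsky [16, 17] characterized the coefficients for which the first inequality holds. They may be distributions, and they may be singular on a dense set.

Several parts of this class have been studied.

- Jaye, Maz'ya and Verbitsky [12] constructed positive solutions for form-bounded potentials and proved reverse Hölder estimates for them.
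- Frazier, Nazarov and Verbitsky [9] gave exponential bounds for Green functions, with different exponents on the two sides.
- Aronson's estimates are known for divergence-free drifts [20, 23], and for form-bounded drifts under additional conditions on the divergence [13].

To our knowledge, no matching upper and lower heat kernel estimates were known for the whole class, even for $-\Delta+V$ or $-\Delta+b\cdot\nabla$.

### 1.2. Assumptions and main results

Let $\mathcal E(u)=\int_X|\nabla u|^2d\mu$ be a strongly local regular Dirichlet form on real $L^2(X,\mu)$, with domain $\mathcal F$ and carré du champ $|\nabla u|^2$. We write $\langle u\rangle_E$ for the average of $u$ over $E$.

We assume that $\mathcal E$ is of *Harnack type* [10, 24]. This means that its intrinsic distance $d$ is complete and defines the topology of $X$, and that for every ball $B$ of radius $r$,
$$
\mu(2B)\le C_0\,\mu(B),\qquad \int_B|u-\langle u\rangle_B|^2d\mu\le C_0r^2\int_B|\nabla u|^2d\mu . \tag{1.1}
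$$
Examples are $\mathbb R^n$, with Lebesgue measure or an $A_2$ weight, and complete manifolds with non-negative Ricci curvature.

Fix $\beta\ge0$ and put $\mathcal E_\beta(u)=\mathcal E(u)+\beta\|u\|_2^2$. Let $(\mathcal Q_t)_{t\in\mathbb R}$ be a measurable family of real bilinear forms on $\mathcal F$, not necessarily symmetric. We assume that for some $0<\lambda\le\Lambda$:

**(Q1)** $\mathcal Q_t$ is *local*, that is, $\mathcal Q_t(u,v)=0$ whenever $uv=0$ a.e.

**(Q2)** $\mathcal Q_t(u,u)\ge\lambda\,\mathcal E_\beta(u)$ and $|\mathcal Q_t(u,v)|\le\Lambda\,\mathcal E_\beta(u)^{1/2}\mathcal E_\beta(v)^{1/2}$.

Any form that is bounded on $\mathcal F$ and obeys Gårding's inequality satisfies (Q2) with $\beta=1$, after a multiple of the $L^2$ scalar product is added.

By Lions' theorem [2, Ch. XVIII], the equation $\partial_tu+\mathcal Q_t(u,\cdot)=0$ has a propagator $T_{t,s}$, $s\le t$, on $L^2(\mu)$. It preserves positivity and extends to bounded functions, see Subsection 2.3. Put
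$$
H_{t,s}=T_{t,s}1,\qquad H^*_{t,s}=T^*_{t,s}1,\qquad G^c_t(x,y)=\frac{1}{\mu(B(x,\sqrt t))}\exp\Big(-\frac{d(x,y)^2}{ct}\Big).
$$

**Theorem A.** *Assume (Q1) and (Q2). There are $C,c_1,c_2,p>0$, depending only on $C_0,\lambda,\Lambda$, with the following properties. If $s<t$ and $\beta(t-s)\le1$, then $T_{t,s}$ has an integral kernel, and for a.e. $(x,y)$*
$$
C^{-1}G^{c_1}_{t-s}(x,y)\le\frac{T_{t,s}(x,y)}{H_{t,s}(x)\,H^*_{t,s}(y)}\le C\,G^{c_2}_{t-s}(x,y). \tag{1.2}
$$
*Moreover, for $H=H_{t,s}$, for $H=H^*_{t,s}$, and for every ball $B$ of radius at least $\sqrt{t-s}$,*
$$
\langle H^2\rangle_B+\langle H^{-p}\rangle_B\le C. \tag{1.3}
$$

For $\beta=0$ the estimates hold for all times. The two factors in (1.2) are the marginals of the kernel, so they cannot be left out. By (1.3), Aronson's original bounds still hold when $x$ and $y$ avoid sets of arbitrarily small relative measure in each ball of radius $\sqrt{t-s}$.

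Our second result constructs the harmonic weights.

**Theorem B.** *Assume (Q1) and (Q2) with $\beta=0$, let $\mathcal Q_t=\mathcal Q$ be independent of $t$, and write $T_t=e^{-tL}=T_{t,0}$. Then there are a.e. positive functions $h,h^*\in\mathcal F_{\rm loc}$ such that:*

*(i) $T_th=h$ and $T^*_th^*=h^*$ for all $t>0$. Every a.e. finite non-negative function with one of these properties is a multiple of $h$ or $h^*$, respectively.*

*(ii) The measure $\omega=hh^*\mu$ is doubling.*

*(iii) For $t>0$ and a.e. $(x,y)$,*
$$
\frac{C^{-1}}{\omega(B(x,\sqrt t))}e^{-\frac{d(x,y)^2}{c_1t}}\le \frac{T_t(x,y)}{h(x)h^*(y)}\le \frac{C}{\omega(B(x,\sqrt t))}e^{-\frac{d(x,y)^2}{c_2t}} .
$$

*The constants depend only on $C_0,\lambda,\Lambda$.*

If $\mathcal Q$ is symmetric, then we may take $h^*=h$, and (i)–(iii) are the assumptions (H1)–(H3) of [22]. Theorem B also shows that having a Doob transform of Harnack type is enough to guarantee harmonic weights for all comparable local forms (Corollary 6.2). Neither inequality in (Q2) can be omitted (Remark 6.4).

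The proof has two main steps. First, locality alone forces an inequality which replaces all computations with coefficients (Lemma 2.1). The use of oscillating factors $e^{iy\psi}$ there goes back to [17]. Second, we run De Giorgi's iteration [4] for $(u-kH)_+$, where $H$ is another solution. This bounds $u/H$ as soon as $H$ has one negative moment, and no weighted Sobolev or Poincaré inequality is needed.

We also use Davies' exponential weights [3], Moser's logarithmic estimate [19], and chaining as in [7]. Estimates of the shape (1.2) were obtained by Varopoulos [25] in Lipschitz domains. An adjoint solution serves as a weight in Escauriaza's bounds for non-divergence equations [6].

Section 2 contains the localization inequality and the energy estimates. In Section 3 we study $H_{t,s}$. Theorems A and B are proved in Sections 4 and 5, and Section 6 contains the applications.

## 2. Preliminaries

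Unless stated otherwise, constants depend only on $C_0,\lambda,\Lambda$, and $A\simeq B$ means $C^{-1}A\le B\le CA$. We omit $d\mu$ from integrals over $X$. Averages over subsets of $\mathbb R\times X$ refer to $d\tau\,d\mu$.

The transposed forms, with time reversed, also satisfy (Q1) and (Q2), and their propagator is $T^*_{t,s}$. So every statement below has a dual version, which we use freely.

### 2.1. The space

We use the following standard facts, see [10, 24]. The metric $d$ is geodesic and closed balls are compact. A Lipschitz function $\phi$ belongs to $\mathcal F_{\rm loc}$, and $|\nabla\phi|\le\operatorname{Lip}\phi$. The product and chain rules hold for $\nabla$. There are $N_0>0$ and $\kappa>1$ such that
$$
\mu(B(x,R))\le C\Big(1+\frac{R+d(x,y)}r\Big)^{N_0}\mu(B(y,r)) \tag{2.1}
$$
and, for $g\in\mathcal F$ supported in a ball $B$ of radius $r$,
$$
\langle|g|^{2\kappa}\rangle_B^{1/\kappa}\le C\,\langle r^2|\nabla g|^2+g^2\rangle_B. \tag{2.2}
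$$
By (2.1), the centre $x$ in $G^c_t(x,y)$ may be replaced by $y$ at the cost of changing the constants.

We write $\mathcal F_c$ and $\operatorname{Lip}_c$ for the compactly supported elements of $\mathcal F$ and the compactly supported Lipschitz functions. By (Q1), $\mathcal Q_t(u,v)$ is well defined for $u\in\mathcal F_{\rm loc}$ and $v\in\mathcal F_c$.

### 2.2. A localization inequality

In this subsection $\mathcal Q$ is a single form satisfying (Q1) and (Q2).

**Lemma 2.1.** *Let $v\in\mathcal F_{\rm loc}$ and $0\le\phi\in\mathcal F_c\cap L^\infty$. Assume that $v$ is bounded or that $\phi$ is Lipschitz. Put $a^2=\mathcal E_\beta(\phi v)$ and $b^2=\int v^2|\nabla\phi|^2$. Then*
$$
\frac\lambda2a^2-Cb^2\le\mathcal Q(v,\phi^2v)\le Ca^2-\frac\lambda2b^2 .
$$

*Proof.* After multiplying by a cut-off function we may assume that $v\in\mathcal F_c$. If $\phi$ is Lipschitz, all terms are continuous in $v\in\mathcal F$. So in both cases we may assume that $v$ is bounded.

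Fix $\delta>0$ and put
$$
w=(\phi+\delta)v,\qquad \psi=-\log(\phi+\delta),\qquad a_\delta^2=\mathcal E_\beta(w).
$$
Then $\psi$ is bounded and $\int w^2|\nabla\psi|^2=b^2$. Extend $\mathcal Q$ complex bilinearly and consider the entire function
$$
q(z)=\mathcal Q(e^{z\psi}w,e^{-z\psi}w).
$$

We claim that $q$ is a polynomial. Given $z$, let $\ell=(1+|z|)^{-1}$ and $\chi_k(s)=(1-|s/\ell-k|)_+$ for $k\in\mathbb Z$. Since $\sum_k\chi_k=1$, (Q1) gives
$$
q(z)=\sum_{|j-k|\le1}\mathcal Q\big(\chi_j(\psi)e^{z(\psi-k\ell)}w,\ \chi_k(\psi)e^{-z(\psi-k\ell)}w\big).
$$
Each argument has the form $F(\psi)w$ with $|F|\le e^2$ and $\operatorname{Lip}F\le C(1+|z|)$. As $\psi$ is bounded, only $O(1+|z|)$ terms are non-zero. Hence $q(z)=O(|z|^3)$ at infinity, and the claim follows from Liouville's theorem.

For real $y$ let $f_1=w\cos y\psi$ and $f_2=w\sin y\psi$. Then $\mathcal E_\beta(f_1)+\mathcal E_\beta(f_2)=a_\delta^2+y^2b^2=:e(y)$, and
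$$
q(iy)=\mathcal Q(f_1,f_1)+\mathcal Q(f_2,f_2)+i\big(\mathcal Q(f_2,f_1)-\mathcal Q(f_1,f_2)\big).
$$
By (Q2),
$$
\lambda e(y)\le\operatorname{Re}q(iy)\le\Lambda e(y),\qquad |\operatorname{Im}q(iy)|\le\Lambda e(y).
$$
Therefore $q(z)=q_0+q_1z-q_2z^2$ with real coefficients satisfying
$$
\lambda a_\delta^2\le q_0\le\Lambda a_\delta^2,\qquad |q_1|\le2\Lambda a_\delta b,\qquad \lambda b^2\le q_2\le\Lambda b^2 .
$$
Since $q(1)=\mathcal Q(v,(\phi+\delta)^2v)$, it remains to apply Young's inequality and let $\delta\to0$. ∎

Constants need not be solutions, so some care is needed when we test with negative powers of $u+\varepsilon$.

**Lemma 2.2.** *There is $p_0>0$ with the following property. Let $0\le p\le p_0$, $0\le u\in\mathcal F_{\rm loc}$, $0\le\phi\in\operatorname{Lip}_c$, $\varepsilon>0$ and $U=u+\varepsilon$. Then*
$$
\mathcal Q(u,\phi^2U^{-1-p})\le-c\int\phi^2U^{-p}|\nabla\log U|^2+C\int U^{-p}\big(|\nabla\phi|^2+\beta\phi^2\big).
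$$

*Proof.* By truncation we may assume that $u$ is bounded. Denote the two integrals on the right by $D^2$ and $R^2$. Let $w=\phi U^{-p/2}$ and $a^2=\mathcal E_\beta(w)$. Then $a\le pD/2+R$.

Apply Lemma 2.1 to $v=U$ and the multiplier $w/U$. Here $b=\|\nabla w-w\nabla\log U\|_2\ge D-a$, so
$$
\mathcal Q(U,w^2/U)\le Ca^2-\frac\lambda4D^2 .
$$

Lemma 2.1 with $v=1$ gives $|\mathcal Q(1,g^2)|\le C\mathcal E_\beta(g)$ for $g\in\mathcal F_c\cap L^\infty$. By polarization,
$$
|\mathcal Q(1,g_1g_2)|\le C\,\mathcal E_\beta(g_1)^{1/2}\mathcal E_\beta(g_2)^{1/2}.
$$
Take $g_1=w$ and $g_2=\varepsilon w/U$. Since $\varepsilon\le U$, we have $\mathcal E_\beta(g_2)^{1/2}\le a+D$. Thus
$$
\mathcal Q(u,w^2/U)=\mathcal Q(U,w^2/U)-\mathcal Q(1,g_1g_2)\le Ca^2-\frac\lambda8D^2 .
$$
Finally $a^2\le p^2D^2+2R^2$, and the lemma follows for small $p_0$. ∎

### 2.3. Solutions

Let $J$ be a compact interval. We call $u$ a *solution on $J$* if $\phi u\in L^2(J;\mathcal F)$ for all $\phi\in\operatorname{Lip}_c$ and
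$$
\frac d{d\tau}\int uv=-\mathcal Q_\tau(u,v)
$$
in the sense of distributions for all $v\in\mathcal F_c$. Then $\phi u\in H^1(J;\mathcal F')$, so $u\in C(J;L^2_{\rm loc})$. Mollification in time gives the usual chain rule: if $\Phi'$ is Lipschitz and $\phi\in\operatorname{Lip}_c$, then
$$
\frac d{d\tau}\int\phi^2\Phi(u)=-\mathcal Q_\tau\big(u,\phi^2\Phi'(u)\big). \tag{2.3}
$$

By (Q1), $\mathcal Q_\tau(u,\phi^2u_+)=\mathcal Q_\tau(u_+,\phi^2u_+)$. So for $\phi\ge0$, Lemma 2.1 yields
$$
\frac d{d\tau}\int\phi^2u_+^2+\lambda\,\mathcal E(\phi u_+)\le C\int u_+^2|\nabla\phi|^2. \tag{2.4}
$$
We record two consequences.

First, given $t,x_0,r$, define the cylinders
$$
Z_\theta=[t-\theta r^2/2,\,t]\times B(x_0,\theta r),\qquad 1\le\theta\le2 .
$$
They have comparable measures. Let $\sigma=2-1/\kappa>1$. If $u$ is a solution on $[t-r^2,t]$, then
$$
\langle u_+^{2\sigma}\rangle_{Z_\theta}^{1/\sigma}\le\frac C{(\theta'-\theta)^2}\,\langle u_+^2\rangle_{Z_{\theta'}},\qquad 1\le\theta<\theta'\le2. \tag{2.5}
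$$
To see this, let $g$ be $u_+$ times a cut-off function between the two cylinders. By (2.4),
$$
\sup_\tau\|g\|_2^2+\int\mathcal E(g)\,d\tau\le \frac{C\mu(B(x_0,r))}{(\theta'-\theta)^{2}}\langle u_+^2\rangle_{Z_{\theta'}}.
$$
Now integrate in time the inequality $\langle g^{2\sigma}\rangle\le\langle g^2\rangle^{\sigma-1}\langle g^{2\kappa}\rangle^{1/\kappa}$ on $B(x_0,2r)$, and use (2.2).

Second, let $\psi$ be $\alpha$-Lipschitz, and let $u$ be a solution with $e^\psi u\in L^2([s,t]\times X)$. Apply (2.4) with $\phi=e^\psi\chi_R$, where the cut-off functions $\chi_R$ increase to $1$ and $|\nabla\chi_R|\le1/R$. Gronwall's lemma gives
$$
\|e^\psi u_\pm(t)\|_2\le e^{C\alpha^2(t-s)}\|e^\psi u_\pm(s)\|_2 .
$$
In particular $T_{t,s}$ preserves positivity. After truncating $\psi$ we also get
$$
\|e^\psi T_{t,s}f\|_2\le e^{C\alpha^2(t-s)}\|e^\psi f\|_2. \tag{2.6}
$$

Hence $T_{t,s}$ extends by continuity to all $f$ with $e^\psi f\in L^2$ for some Lipschitz $\psi$. By (2.4), $\tau\mapsto T_{\tau,s}f$ is still a solution. The law $T_{t,s}=T_{t,\tau}T_{\tau,s}$ and the duality with $T^*_{t,s}$ extend as well. By (2.1), this applies to $f=1$.

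## 3. The functions $H_{t,s}$

### 3.1. Moments

**Proposition 3.1.** *Estimate (1.3) holds with $p=p_0$.*

*Proof.* Let $B=B(x_0,r)$ with $r^2\ge t-s$, and let $\psi=-d(x_0,\cdot)/r$. By (2.1), $\int e^{2\psi}\le C\mu(B)$. So (2.6) gives $\langle H_{t,s}^2\rangle_B\le C$.

Let $U=H_{\tau,s}+\varepsilon$ and $\phi=(e^\psi-\delta)_+$ with $\delta>0$. By (2.3) and Lemma 2.2,
$$
\frac d{d\tau}\int\phi^2U^{-p}=p\,\mathcal Q_\tau(H_{\tau,s},\phi^2U^{-1-p})\le C(r^{-2}+\beta)\int e^{2\psi}U^{-p}.
$$
The last integral is finite because $U\ge\varepsilon$. Integrate in time and let $\delta\to0$. Since $U\ge1$ at time $s$ and $(r^{-2}+\beta)(t-s)\le2$, Gronwall's lemma gives
$$
\int e^{2\psi}(H_{t,s}+\varepsilon)^{-p}\le C\mu(B).
$$
Now let $\varepsilon\to0$. ∎

In particular $0<H_{t,s}<\infty$ a.e. If two non-negative functions $H,H'$ satisfy (1.3) on $B$, then the Cauchy–Schwarz and Jensen inequalities give
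$$
\langle H\rangle_B\simeq1,\qquad\langle HH'\rangle_B\simeq1. \tag{3.1}
$$

### 3.2. Comparison of two solutions

The next proposition replaces the local boundedness of solutions.

**Proposition 3.2.** *Let $u$ and $H\ge0$ be solutions on $[t-r^2,t]$, and assume that $\langle H^{-p}\rangle_{Z_2}\le K$. Then*
$$
u(t,x)\le C_K\,H(t,x)\,\langle u_+^2\rangle_{Z_2}^{1/2}\qquad\text{for a.e. }x\in B(x_0,r).
$$

*Proof.* By homogeneity it suffices to show that $u(t)\le H(t)$ on $B(x_0,r)$ whenever $\langle u_+^2\rangle_{Z_2}$ is smaller than a constant depending on $K$. For $j\ge0$ put
$$
w_j=\big(u-(1-2^{-j})H\big)_+,\qquad Z^j=Z_{1+2^{-j}},\qquad Y_j=\langle w_j^2\rangle_{Z^j}.
$$
Each $w_j$ is the positive part of a solution. So (2.5) gives
$$
\langle w_j^{2\sigma}\rangle_{Z^{j+1}}^{1/\sigma}\le C4^jY_j .
$$

Let $m_j$ be the relative measure of $\{w_{j+1}>0\}$ in $Z^{j+1}$. On this set $w_j>2^{-j-1}H$. Separating the part where $H<\delta$, we obtain
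$$
m_j\le CK\delta^p+C4^j\delta^{-2}Y_j\qquad\text{for every }\delta>0 .
$$
Choosing $\delta=Y_j^{1/(2+p)}$ gives $m_j\le C_K4^jY_j^{p/(2+p)}$.

Since $w_{j+1}\le w_j$, Hölder's inequality yields
$$
Y_{j+1}\le C4^jY_j\,m_j^{1-1/\sigma}\le C_K16^jY_j^{1+\gamma},\qquad\gamma=\frac p{2+p}\Big(1-\frac1\sigma\Big)>0 .
$$
If $Y_0$ is small enough, this recursion forces $Y_j\to0$. Thus $u\le H$ a.e. on $Z_1$. By continuity in $L^2_{\rm loc}$, the inequality also holds at time $t$. ∎

**Corollary 3.3.** *Let $s'\le s<t$, $\beta(t-s')\le1$ and $N=(t-s')/(t-s)$. Then a.e.*
$$
H_{t,s'}\le CN^{N_0}H_{t,s},\qquad H_{t,s}\le C_NH_{t,s'},
$$
*where $C_N$ is bounded for bounded $N$.*

*Proof.* Take $r^2=t-s$ and any $x_0$. On $Z_2$, the averages of $H^2$ and $H^{-p}$ are at most $C$ for $H=H_{\cdot,s}$. By (1.3) and (2.1), they are at most $CN^{N_0}$ for $H=H_{\cdot,s'}$. Apply Proposition 3.2 to these two solutions, in both orders. ∎

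## 4. Proof of Theorem A

Estimate (1.3) is Proposition 3.1. We prove (1.2) in three steps.

### 4.1. The upper estimate

Let $r^2=(t-s)/2$ and $m=s+r^2$. Fix $x_0,y_0\in X$ and a bounded $\alpha$-Lipschitz function $\psi$.

For $g\in L^2$, apply Proposition 3.2 to $u=\pm T_{\cdot,m}g$ and $H=H_{\cdot,s}$. Together with (2.6), it gives for a.e. $x\in B(x_0,r)$
$$
|T_{t,m}g(x)|\le C\,H_{t,s}(x)\,\frac{e^{-\psi(x_0)+2\alpha r+C\alpha^2r^2}}{\mu(B(x_0,r))^{1/2}}\,\|e^\psi g\|_2 .
$$
The same holds for $T^*_{m,s}$ on $B(y_0,r)$, with $-\psi$ and $H^*_{t,s}$. By duality, for $f\in L^2$ supported in $B(y_0,r)$,
$$
\|e^\psi T_{m,s}f\|_2\le C\,\frac{e^{\psi(y_0)+2\alpha r+C\alpha^2r^2}}{\mu(B(y_0,r))^{1/2}}\int|f|H^*_{t,s}.
$$

Let $D=d(x_0,y_0)$. Take $\psi=\alpha\min(d(y_0,\cdot),D)$ with $\alpha=cD/r^2$ and $c$ small. Combining the two estimates, we get for a.e. $x\in B(x_0,r)$
$$
|T_{t,s}f(x)|\le\frac{C\,H_{t,s}(x)\,e^{-c'D^2/r^2}}{\mu(B(x_0,r))^{1/2}\mu(B(y_0,r))^{1/2}}\int|f|H^*_{t,s}.
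$$
By the Dunford–Pettis theorem, $T_{t,s}$ has a kernel on $B(x_0,r)\times B(y_0,r)$ with the corresponding pointwise bound. Countably many such products cover $X\times X$. In view of (2.1), the upper estimate in (1.2) follows.

### 4.2. The lower estimate near the diagonal

Now let $r^2=t-s$, $B=B(y_0,r)$ and $I=[s+r^2/2,t]$. Let $0\le f\in L^2$ be supported in $B$, with $\int fH^*_{t,s}=\mu(B)$. Write $u(\tau)=T_{\tau,s}f$ and $H(\tau)=H_{\tau,s}$. We shall prove that
$$
u(t)\ge c\,H(t)\qquad\text{a.e. on }4B. \tag{4.1}
$$

*Step 1: $u$ has mass at every time.* For $\tau\in I$, the dual of Corollary 3.3 gives $H^*_{\tau,s}\le CH^*_{t,s}$. So by Subsection 4.1,
$$
u(\tau,x)\le C\,H(\tau,x)\,e^{-c\,d(x,y_0)^2/r^2}. \tag{4.2}
$$
On the other hand,
$$
\int u(\tau)H^*_{t,\tau}=\int fH^*_{t,s}=\mu(B).
$$
By (4.2), (3.1) and (2.1), we can fix $K\ge6$ so large that the complement of $KB$ contributes at most $\mu(B)/2$ to this integral. The Cauchy–Schwarz inequality and (1.3) then give a constant $c_0\in(0,1)$ with
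$$
\langle u(\tau)^2\rangle_{KB}\ge2c_0^2,\qquad\tau\in I. \tag{4.3}
$$

Let $Z=I\times KB$. Covering $KB$ by boundedly many balls of radius $r$, we obtain from (2.5) and (1.3)
$$
\langle H^{2\sigma}\rangle_Z\le C. \tag{4.4}
$$
Given $\eta>0$, call $\tau\in I$ *good* if $\langle H(\tau)^{2\sigma}\rangle_{KB}\le C/\eta$, with $C$ from (4.4). The other times have relative measure at most $\eta$ in $I$. At a good time, (4.2), (4.3) and Hölder's inequality give
$$
\mu\{x\in KB:u(\tau,x)\ge c_0\}\ge c_\eta\,\mu(KB). \tag{4.5}
$$

*Step 2: $u$ is rarely small.* Let $0<\delta<c_0/4$ and $U=u+\delta$. Choose $\phi\ge0$ equal to $1$ on $KB$ and supported in $2KB$, with $\phi\le1$ and $|\nabla\phi|\le1/r$. Since $\beta\le r^{-2}$, (2.3) and Lemma 2.2 with $p=0$ give
$$
\frac d{d\tau}\int\phi^2\log U\ge c\int_{KB}|\nabla\log U|^2-C\mu(B)r^{-2}.
$$
We have $\log\delta\le\log U\le u$, and $\int u(t)\le C\mu(B)$ by (4.2). Hence
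$$
\int_I\int_{KB}|\nabla\log U|^2\,d\mu\,d\tau\le C\mu(B)\log(1/\delta). \tag{4.6}
$$

The function $g=(\log(c_0/U))_+$ vanishes on the set in (4.5). So at good times the Poincaré inequality yields
$$
\int_{KB}g^2\le C_\eta r^2\int_{KB}|\nabla\log U|^2 .
$$
Also $g\ge\log(c_0/2\delta)$ on $\{u<\delta\}$. By (4.6), the relative measure of $\{u<\delta\}$ in $Z$ is at most
$$
\eta+C_\eta\frac{\log(1/\delta)}{\log^2(c_0/2\delta)} .
$$
As $\eta$ is arbitrary, this relative measure is $o(1)$ when $\delta\to0$. Here and below, the rate in $o(1)$ depends only on $C_0,\lambda,\Lambda$.

*Step 3: comparison with $H$.* The set $\{u<\delta^2H\}$ is contained in $\{u<\delta\}\cup\{H>1/\delta\}$. By Step 2 and (4.4), its relative measure in $Z$ is $o(1)$. Using (4.4) once more,
$$
\big\langle(\delta^2H-u)_+^2\big\rangle_Z\le\delta^4\big\langle H^2\mathbf 1_{\{u<\delta^2H\}}\big\rangle_Z=o(1)\,\delta^4 .
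$$

Apply Proposition 3.2 to the solutions $\delta^2H-u$ and $H$, with radius $r/\sqrt2$ and any centre $x_0\in4B$. The cylinder used there lies in $Z$ and has comparable measure. We obtain
$$
\delta^2H(t)-u(t)\le o(1)\,\delta^2H(t)\qquad\text{a.e. on }4B .
$$
A sufficiently small $\delta$ gives (4.1).

Since $f$ and $y_0$ were arbitrary, we have shown that
$$
T_{t,s}(x,y)\ge\frac{c\,H_{t,s}(x)H^*_{t,s}(y)}{\mu(B(y,\sqrt{t-s}))}\qquad\text{for a.e. }(x,y)\text{ with }d(x,y)\le3\sqrt{t-s}. \tag{4.7}
$$

### 4.3. The lower estimate in general

Fix $x_0,y_0\in X$. Let $N$ be the least integer with $N\ge2+d(x_0,y_0)^2/(t-s)$. Put $\rho^2=(t-s)/N$ and $t_i=s+i\rho^2$.

Choose equally spaced points $z_0=y_0,\dots,z_N=x_0$ on a geodesic, and let $B_i=B(z_i,\rho)$. Then $d(z_i,z_{i+1})\le\rho$, so points of consecutive balls are within distance $3\rho$.

Write $T_{t,s}=T_{t_N,t_{N-1}}\cdots T_{t_1,t_0}$, restrict the intermediate integrations to the balls $B_i$, and use (4.7). For a.e. $(x,y)\in B_N\times B_0$ this gives
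$$
T_{t,s}(x,y)\ge\frac{c^N}{\mu(B_0)}\,H_{t,t_{N-1}}(x)\,H^*_{t_1,s}(y)\prod_{i=1}^{N-1}\big\langle H_{t_i,t_{i-1}}H^*_{t_{i+1},t_i}\big\rangle_{B_i}.
$$
Each average is at least $c$ by (3.1). By Corollary 3.3 and its dual,
$$
H_{t,t_{N-1}}\ge cN^{-N_0}H_{t,s},\qquad H^*_{t_1,s}\ge cN^{-N_0}H^*_{t,s}.
$$
Thus, with a smaller $c$,
$$
T_{t,s}(x,y)\ge \frac{c^N\,H_{t,s}(x)H^*_{t,s}(y)}{\mu(B(y,\sqrt{t-s}))} .
$$
Since $N\le C+Cd(x,y)^2/(t-s)$, this is the lower estimate in (1.2) on $B_N\times B_0$. Countably many such products cover $X\times X$, and Theorem A is proved. ∎

## 5. Proof of Theorem B

Write $H_t=T_t1$ and $H_t^*=T_t^*1$. Since $H_{t,s}=H_{t-s}$, Corollary 3.3 shows that
$$
H_{t'}\simeq H_t\quad\text{and}\quad H^*_{t'}\simeq H^*_t\qquad\text{a.e., whenever }t'\simeq t. \tag{5.1}
$$

Fix a large constant $M$ such that $G^{c_2}_t(x,y)\le CG^{c_1}_{Mt}(x',y)$ whenever $d(x,x')\le2\sqrt t$. By Theorem A and (5.1), for every measurable $g\ge0$ and every ball $B$ of radius $\sqrt t$,
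$$
\operatorname*{ess\,sup}_B\frac{T_tg}{H_t}\le C\operatorname*{ess\,inf}_B\frac{T_{Mt}g}{H_t}. \tag{5.2}
$$

**Construction of $h$.** For $\tau>0$ put $u_\tau=\tau^{-1}\int_\tau^{2\tau}H_s\,ds$. By (5.1), for $t\le\tau$ we have
$$
u_\tau\simeq H_\tau\simeq T_tu_\tau\simeq T_{Mt}u_\tau,\qquad|T_tu_\tau-u_\tau|\le C\frac t\tau\,u_\tau. \tag{5.3}
$$
So (5.2) shows that $u_\tau/H_t$ is comparable to a constant on each ball $B$ of radius $\sqrt t\le\sqrt\tau$. By (3.1), this means that
$$
u_\tau\simeq\langle u_\tau\rangle_B\,H_t\qquad\text{a.e. on }B. \tag{5.4}
$$

We claim that for all balls $B$, uniformly in $\tau$,
$$
\langle u_\tau^2\rangle_{2B}^{1/2}\le C\langle u_\tau\rangle_B. \tag{5.5}
$$
If $2B$ has radius at most $\sqrt\tau$, apply (5.4) on $2B$ and use (1.3). For larger balls both sides are comparable to $1$, by $u_\tau\simeq H_\tau$ and (1.3).

Fix $B_0=B(x_0,1)$ and normalize $v_\tau=u_\tau/\langle u_\tau\rangle_{B_0}$. By (5.5), $\int_{B(x_0,R)}v_\tau^2$ grows at most polynomially in $R$, uniformly in $\tau$. So $(v_\tau)$ is bounded in the Hilbert space $L^2(e^{-2d(x_0,\cdot)}\mu)$, on which each $T_t$ is bounded by (2.6).

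Let $h$ be a weak limit of $v_\tau$ along a sequence $\tau\to\infty$. Then $h\ge0$ and $\langle h\rangle_{B_0}=1$, and (5.3) gives $T_th=h$. As $t\mapsto T_th$ is a solution, $h\in\mathcal F_{\rm loc}$ and $\mathcal Q(h,v)=0$ for all $v\in\mathcal F_c$.

The inequalities (5.4) pass to weak limits. Hence, for every ball $B$ of radius $\sqrt t$,
$$
h\simeq\langle h\rangle_B\,H_t\quad\text{a.e. on }B,\qquad\langle h\rangle_{2B}\simeq\langle h\rangle_B. \tag{5.6}
$$
The second relation follows from the first one on $2B$ and (1.3). In particular $h>0$ a.e. We construct $h^*$ in the same way from $T_t^*$.

**Proof of (ii) and (iii).** By (5.6), its dual and (3.1),
$$
\omega(B)\simeq\langle h\rangle_B\langle h^*\rangle_B\,\mu(B).
$$
Together with (5.6), this proves (ii). Moreover, for a.e. $(x,y)$,
$$
H_t(x)H_t^*(y)\simeq\frac{h(x)h^*(y)}{\langle h\rangle_{B(x,\sqrt t)}\langle h^*\rangle_{B(y,\sqrt t)}} .
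$$
The measure $h^*\mu$ is doubling. So moving the centre of the last ball from $y$ to $x$ costs at most a power of $1+d(x,y)/\sqrt t$, which the Gaussian factors absorb. Now (iii) follows from (1.2).

**Uniqueness.** Let $g\ge0$ be finite a.e., with $T_tg=g$ for all $t$. By (5.2) and (5.6),
$$
\operatorname*{ess\,sup}_Bg/h\le C\operatorname*{ess\,inf}_Bg/h
$$
for every ball $B$. Put $m=\operatorname*{ess\,inf}_Xg/h$, apply this inequality to $g-mh$, and let $B$ increase to $X$. We get $g=mh$. The same argument works for $h^*$. This proves (i), and Theorem B follows. ∎

## 6. Applications

### 6.1. Operators on $\mathbb R^n$

Let $L$ be a second order differential operator whose coefficients are real distributions, and put $\mathcal Q(u,v)=\langle Lu,v\rangle$ for $u,v\in C_c^\infty(\mathbb R^n)$. If (Q2) holds for such functions, then $\mathcal Q$ extends to $W^{1,2}(\mathbb R^n)$.

The extension satisfies (Q1). Indeed, by mollification it vanishes on pairs with disjoint compact supports. If $u,v\ge0$ and $uv=0$, choose $f_k\in C_c^\infty$ with $f_k\to u-v$ in $W^{1,2}$. The functions $(f_k-\varepsilon)_+$ and $(-f_k-\varepsilon)_+$ have disjoint compact supports. They converge to $u$ and $v$ as $\varepsilon\to0$ and then $k\to\infty$. For general $u,v$ we split into positive and negative parts.

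So Theorem A applies to every such operator, also with time-dependent coefficients. Here is a concrete case.

**Corollary 6.1.** *Let $L_t=-\Delta+b(t,x)\cdot\nabla+V(t,x)$. Suppose that for all $t$ and $u\in C_c^\infty(\mathbb R^n)$,*
$$
\int|b|^2u^2\le\delta^2\mathcal E_\beta(u),\qquad\int V_-u^2\le\gamma\,\mathcal E_\beta(u),\qquad\int V_+u^2\le K\,\mathcal E_\beta(u),
$$
*where $\delta,\gamma\ge0$ and $\delta+\gamma<1$. Then (1.2) and (1.3) hold for $\beta(t-s)\le1$. If $V=0$, then $H_{t,s}=1$.*

*Proof.* The forms of $L_t+\beta$ satisfy (Q2) with $\lambda=1-\delta-\gamma$. Adding $\beta$ changes the kernel and its marginals by the factor $e^{-\beta(t-s)}\simeq1$. If $V=0$, the constant $1$ is a solution, and it equals $H_{\cdot,s}$ by the weighted estimate in Subsection 2.3. ∎

Thus the transition density of a diffusion with a form-bounded drift, $\delta<1$, lies between two Gaussians multiplied by one function of the terminal point. No condition on $\operatorname{div}b$ is needed.

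If $L_t1=L_t^*1=0$, both marginals equal $1$, and we recover the two-sided bounds of [1, 20, 23]. In general, Theorem A shows that the classical upper Gaussian estimate holds if and only if $T_{t,s}$ is uniformly bounded on $L^1$ and on $L^\infty$.

### 6.2. Stability and Dirichlet problems

**Corollary 6.2.** *Let $\mathcal Q_0$ be a closed non-negative symmetric form on $L^2(X,\mu)$. Suppose that for some $h_0>0$ the form $u\mapsto\mathcal Q_0(h_0u,h_0u)$ is a Dirichlet form of Harnack type on $L^2(h_0^2\mu)$, with intrinsic distance $d$. Let $\mathcal Q$ be a local form on the domain of $\mathcal Q_0$ such that*
$$
\mathcal Q(u,u)\ge\lambda\mathcal Q_0(u,u),\qquad|\mathcal Q(u,v)|^2\le\Lambda^2\mathcal Q_0(u,u)\mathcal Q_0(v,v).
$$
*Then there are $h,h^*>0$ for which the semigroup of $\mathcal Q$ satisfies (i)–(iii) of Theorem B.*

*Proof.* The form $(u,v)\mapsto\mathcal Q(h_0u,h_0v)$ on $L^2(h_0^2\mu)$ satisfies (Q1) and (Q2) with $\beta=0$. Let $\tilde h,\tilde h^*$ be its weights from Theorem B. Its heat kernel is $T_t(x,y)/(h_0(x)h_0(y))$. So we may take $h=h_0\tilde h$ and $h^*=h_0\tilde h^*$. ∎

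Let $\Omega\subset\mathbb R^n$ be an unbounded inner uniform domain with non-polar complement. Gyrya and Saloff-Coste [10, Ch. 5] proved that the Dirichlet integral on $W^{1,2}_0(\Omega)$ satisfies the assumption on $\mathcal Q_0$. Here $h_0$ is the harmonic profile, and $X$ is the completion of $\Omega$ in its inner metric.

Corollary 6.2 therefore gives two-sided Dirichlet heat kernel estimates, for all times, for every local form that is bounded and coercive with respect to this Dirichlet integral. Bounded lower order coefficients were treated in [14].

For example, let $\Omega$ be the region above a Lipschitz graph and $\rho=\operatorname{dist}(\cdot,\partial\Omega)$. By Hardy's inequality, the corollary covers $-\operatorname{div}(A\nabla)+b\cdot\nabla+V$ for all bounded measurable elliptic $A$ and all measurable $b,V$ with
$$
|b|\le\varepsilon/\rho,\qquad-\varepsilon/\rho^2\le V\le K/\rho^2 .
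$$
Here $K$ is arbitrary, and $\varepsilon$ depends on the ellipticity and the Lipschitz constant.

### 6.3. Hardy spaces

Let $L$ be self-adjoint, and let $H^1_L$ be the Hardy space defined by the norm $\|\sup_t|T_tf|\|_1$. Following [22], a $[\mu,h]$-atom is a function $a$ supported in a ball $B$ with
$$
\int a^2h^{-1}d\mu\le\Big(\int_Bh\,d\mu\Big)^{-1},\qquad\int ah\,d\mu=0 .
$$
Such atoms generate a space $H^1_{at}[\mu,h]$. The space $BMO[\mu,h]$ is defined by the seminorm
$$
\sup_B\inf_c\Big(\int_B|g-ch|^2h\,d\mu\Big/\int_Bh\,d\mu\Big)^{1/2}.
$$

Theorems A and B of [22] assume that $\mu$ is doubling and infinite, that $0\le T_t(x,y)\le CG^c_t(x,y)$, that (H1)–(H3) hold, and that $h^{-1}\in A_q(h^2\mu)$ for a certain $q\ge1$. They conclude that $H^1_L=H^1_{at}[\mu,h]$, with dual $BMO[\mu,h]$. We can now verify all these assumptions at once.

**Corollary 6.3.** *In Theorem B, assume that $\mathcal Q$ is symmetric, $\mu(X)=\infty$, and $\sup_t\|T_t\|_{L^1\to L^1}<\infty$. Then $H^1_L=H^1_{at}[\mu,h]$ with equivalent norms, and the dual space is $BMO[\mu,h]$.*

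*Proof.* We have $H_t=H_t^*\le C$, so Theorem A gives the upper Gaussian estimate. Theorem B gives (H1)–(H3), after a modification on null sets. If $B$ has radius $\sqrt t$, the lower bound in (iii) shows that for a.e. $x\in B$,
$$
C\ge T_t1(x)\ge c\,h(x)\,\frac{\int_Bh\,d\mu}{\int_Bh^2d\mu}.
$$
This says that $h^{-1}\in A_1(h^2\mu)$. Hence $h^{-1}\in A_q(h^2\mu)$ for every $q\ge1$. ∎

The corollary includes both Schrödinger examples of [22]. It also covers potentials that change sign or are distributions, provided that (Q2) holds with $\beta=0$ and the semigroup is bounded on $L^1$.

**Remark 6.4.** Both inequalities in (Q2) are needed. Take $\beta=0$.

The operator $-\Delta+1$ satisfies the first inequality but not the second. Its marginals equal $e^{-t}$, and (1.2) fails for large $t$.

Next let $n\ge5$ and $L=-\Delta-n(n-2)(1+|x|^2)^{-2}$. Its form is non-negative, and it satisfies the second inequality by Hardy's inequality. The function $(1+|x|^2)^{1-n/2}$ lies in $L^2$ and is annihilated by $L$. So $\int_BT_t\mathbf 1_B$ does not tend to $0$ as $t\to\infty$. This is incompatible with (ii) and (iii) of Theorem B, since a doubling measure on $\mathbb R^n$ is infinite.
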